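\documentclass[12pt]{elsarticle}

\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]

\def\C{{\bf C}}
\def\EE{\mathbb{E}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cV{\mathcal{V}}
\def\cY{\mathcal{Y}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\begin{frontmatter}

\title{A zero-free region and a topological expansion for the generalized spherical functions of type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the generalized spherical functions of the root system $A_{n-1}$ have no zeros in an explicit complex domain, for every rank and every positive multiplicity. The result holds in the trigonometric Dunkl setting and in the Dunkl setting, where the size of the domain is optimal up to an absolute constant. We deduce that the free energy has an asymptotic expansion to all orders in $1/n$, uniformly for complex arguments. For the unitary Harish-Chandra--Itzykson--Zuber integral, this was conjectured by Goulden, Guay-Paquet and Novak and proved by Novak. We settle the problem for the orthogonal and symplectic integrals and for every $\beta>0$. Our starting point is a differential equation along rays which remains valid for complex arguments.
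\end{abstract}

\begin{keyword}
generalized spherical function, Dunkl kernel, HCIZ integral, Jack polynomial, zero-free region, topological expansion
\end{keyword}

\end{frontmatter}

\section{Introduction}\label{intro}

We first fix the setting; see \cite{Opdam,Sawyer} for more details. Let $n\geq2$ and $W=S_n$. Let $m>0$ be the multiplicity of the root system $A_{n-1}$ (the parameter $\beta$ of random matrix theory) and let $k=m/2$. On $\C^n$, we use the bilinear form $\langle\lambda,X\rangle=\sum_i\lambda_i\,x_i$ and the norm $\|X\|=\max_i|x_i|$. If $r_{ij}$ exchanges $x_i$ and $x_j$ and $\rho_i=k\,(n+1-2\,i)/2$, the Dunkl and Cherednik operators are
\begin{align*}
T_\xi&=\partial_\xi+k\,\sum_{i<j}\,\frac{\xi_i-\xi_j}{x_i-x_j}\,(1-r_{ij}),\\
D_\xi&=\partial_\xi+k\,\sum_{i<j}\,\frac{\xi_i-\xi_j}{1-e^{-(x_i-x_j)}}\,(1-r_{ij})-\langle\rho,\xi\rangle.
\end{align*}
Let $E(\lambda,\cdot)$ and $G(\lambda,\cdot)$ be their respective analytic joint eigenfunctions with eigenvalues $\langle\lambda,\xi\rangle$ and value 1 at the origin. The generalized spherical functions are
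\begin{align*}
J(\lambda,X)=\frac{1}{n!}\,\sum_{w\in W}\,E(\lambda,w\cdot X),\qquad
F(\lambda,X)=\frac{1}{n!}\,\sum_{w\in W}\,G(\lambda,w\cdot X).
\end{align*}
In the notation of \cite{Sawyer}, $\psi^{(m)}_\lambda(e^X)=J(i\,\lambda,X)$ and $\phi^{(m)}_\lambda(e^X)=F(i\,\lambda/2,2\,X)$.

When $m=1$, 2 or 4, $J$ is the Harish-Chandra--Itzykson--Zuber (HCIZ) integral over the orthogonal, unitary or compact symplectic group $K$:
\begin{align}
J(\lambda,X)=\int_K\,\exp\Big(\sum_{i,j}\,\lambda_i\,x_j\,|u_{ij}|^2\Big)\,du.\label{HCIZ}
\end{align}
The free energy $n^{-2}\log J(k\,n\,\Lambda,X)$ has a formal expansion in powers of $1/n$, called the topological expansion. Its study goes back to Itzykson and Zuber \cite{IZ}, and Collins \cite{Collins} proved the convergence of each Taylor coefficient in the unitary case. The problem is to show that the formal expansion describes the function itself on a complex domain which does not depend on $n$. The integral then oscillates, and it is not even clear that its logarithm exists.

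For $m=2$, Goulden, Guay-Paquet and Novak \cite{GGN} showed that complex convergence is equivalent to the existence of a zero-free neighbourhood independent of $n$, and they conjectured that there is one. A proof for $m=2$ was given by Novak \cite{Novak}. As far as we know, the problem has remained open for every other multiplicity, including the orthogonal group. We solve it here for all $m>0$, both for $J$ and for $F$.

For general $m$ there is no group $K$. Sawyer \cite{Sawyer} replaces (\ref{HCIZ}) by a Laplace-type representation over the convex hull $C(X)$ of $W\cdot X$, built by iterating a positive kernel. His iteration lowers the rank. This does not suit our problem, since $\lambda$ would remain of order $k\,n$ while the rank decreases. We solve a differential equation along rays by an iteration in fixed rank, which gives a similar representation.

Throughout the paper,
\begin{align*}
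\theta=1+k\,n,\qquad \eps=1/400.
\end{align*}

In Section \ref{Rep}, we set up the iteration for complex $X$. In Section \ref{Zeros}, we prove that $F$ and $G$ do not vanish when $\|X\|\,(2+\|\lambda\|/\theta)<\eps$ (Theorem \ref{trig}).

In Section \ref{Dunkl}, we take rational limits and find that $J$ and $E$ do not vanish when $\|X\|\,\|\lambda\|<\eps\,\theta$ (Theorem \ref{flat}). Sawyer's formula for non-regular $X$ shows that only the constant can be improved.

In Section \ref{Top}, we deduce the topological expansion to all orders in both settings (Theorem \ref{expansion}).

\section{A Laplace-type representation for complex arguments}\label{Rep}

We recall the flat version of the results of \cite[Corollary 4.1 and Theorem 4.2]{Sawyer}. For real $X$, regular or not,
\begin{align}
J(\lambda,X)=\frac{\Gamma(k\,n)}{\Gamma(k)^n}\,e^{\lambda_n\,\sum_p x_p}\,\int\,J(\lambda_0,\xi)\,(\beta_1\cdots\beta_n)^{k-1}\,d\beta.\label{rank}
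\end{align}
Here the integral is over the simplex $\beta_p\geq0$, $\sum_p\beta_p=1$, the $\xi_j$ are the $n-1$ roots of $\sum_p\beta_p\prod_{i\not=p}(x-x_i)$, and $\lambda_0=(\lambda_i-\lambda_n)_{i<n}$. If the entries of $X$ are not all equal, the iteration of (\ref{rank}) gives
\begin{align}
J(\lambda,X)=\int_{C(X)}\,e^{\langle\lambda,H\rangle}\,\check K(H,X)\,dH\label{Laplace}
\end{align}
with a probability density $\check K(\cdot,X)$.

We now describe the iteration in fixed rank.

\begin{definition}\label{defL}
For $w\in W$, let $X_w=(x_{w(1)},\dots,x_{w(n)})$ and $y_{ij}(w)=x_{w(i)}-x_{w(j)}$. Let $\tau_{ij}$ be the transposition of $i$ and $j$, with $\tau_{ii}$ the identity. For a function $u$ on $W$, let
\begin{align*}
\nabla_{ij}u(w)=u(w\,\tau_{ij})-u(w),\qquad L=\frac1n\,\sum_{i<j}\,\nabla_{ij}.
\end{align*}
With $B(y)=y/(1-e^{-y})$ and $0<s\leq1$, let
\begin{align*}
\cV(s)\,u(w)=\langle\lambda+\rho,X_w\rangle\,u(w)+\frac ks\,\sum_{i<j}\,\big(B(s\,y_{ij}(w))-1\big)\,\nabla_{ij}u(w).
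\end{align*}
\end{definition}

The operators $e^{t\,L}$, $t\geq0$, form the Markov semigroup of random transpositions. We write $a^{L}=e^{(\log a)\,L}$.

We have $B(2\,\zeta)=\zeta+\zeta\,\coth\zeta$, and $|\zeta\,\coth\zeta-1|\leq|\zeta|$ when $|\zeta|\leq1$. Hence $|B(s\,y_{ij})-1|\leq2\,s\,\|X\|$ for $\|X\|<1$. The norm of $\cV(s)$ on $\ell^\infty(W)$ is then at most
\begin{align*}
C_0=n\,\|X\|\,(\|\lambda\|+3\,k\,n).
\end{align*}

\begin{proposition}\label{iter}
Let $\lambda\in\C^n$, $\|X\|<1$ and $0\leq\delta<1$. The equation
\begin{align}
U_\delta(s)=1+\int_\delta^s\,(s/\sigma)^{k\,n\,L}\,\cV(\sigma)\,U_\delta(\sigma)\,d\sigma,\qquad\delta<s\leq1,\label{Volterra}
\end{align}
has a unique bounded solution with values in $\ell^\infty(W)$.
\begin{enumerate}
\item $U_\delta(1)$ is holomorphic in $(\lambda,X)$ and bounded by $e^{C_0}$. It tends to $U_0(1)$ locally uniformly as $\delta\to0$.
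\item $U_0(1,w)$ is the holomorphic continuation of $G(\lambda,X_w)$ to $\|X\|<1$.
\item For $\delta>0$, $U_\delta$ is the solution of
\begin{align}
s\,\partial_sU=k\,\sum_{i<j}\,B(s\,y_{ij}(w))\,\nabla_{ij}U+s\,\langle\lambda+\rho,X_w\rangle\,U\label{ray}
\end{align}
with $U_\delta(\delta)=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
We solve (\ref{Volterra}) by iteration. The $d$-th term is an integral over $\delta<\sigma_d<\dots<\sigma_1<s$. Its integrand is holomorphic, independent of $\delta$, and bounded by $C_0^d$, since Markov operators are contractions. This gives existence, uniqueness and part 1.

Equation (\ref{ray}) reads $s\,\partial_sU=k\,n\,L\,U+s\,\cV(s)\,U$, so part 3 is the variation of constants formula.

Finally, let $X$ be small and regular. We evaluate $D_\xi G=\langle\lambda,\xi\rangle\,G$ at the point $s\,X_w$ with $\xi=X_w$, and find that $U(s,w)=G(\lambda,s\,X_w)$ satisfies (\ref{ray}). Since $U(s)\to1$ as $s\to0$, it satisfies (\ref{Volterra}) with $\delta=0$. Part 2 follows.
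\end{proof}

\begin{remark}\label{FK}
The functions $U_\delta$ are Laplace transforms. Start at $w(1)=w$, let $s$ decrease, and multiply $w(s)$ on the right by each $\tau_{ij}$, $i<j$, at the rate $k\,ds/s$. For $\delta>0$, the Feynman--Kac formula for (\ref{ray}) is
\begin{align}
U_\delta(1,w)=\EE\,\big[\Xi\,e^{\langle\lambda+\rho,H\rangle}\big],\qquad H=\int_\delta^1X_{w(s)}\,ds.\label{LaplaceC}
\end{align}
The weight $\Xi$ is the product of the factors $B(s\,y_{ij})$, taken just before each jump, and of $\exp\big(-k\int_\delta^1\sum_{i<j}(B(s\,y_{ij})-1)\,ds/s\big)$. It does not depend on $\lambda$ and it is positive for real $X$.

When $\delta=0$, the vector $H$ lies in $C(X)$. If moreover $w$ is uniformly distributed, then $h_n=\sum_p\beta_p\,x_p$, where $\beta_p$ is the time during which $w(s)(n)=p$. By the stick-breaking construction of \cite{Sethuraman}, $\beta$ has the Dirichlet distribution which appears in (\ref{rank}).

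We claim no novelty for this section. Equations along rays are used in \cite{Opdam,RdJ}, chains of reflections in \cite{JJLW}, and a positive Laplace representation of $G$ is obtained in \cite{MS}.
\end{remark}

\section{Zeros of the spherical function}\label{Zeros}

We will show that the integrals (\ref{LaplaceC}) do not vanish. The potential in (\ref{ray}) can exceed the spectral gap by a factor of order $n$, so it is not a small perturbation. We first remove it by means of a factor $e^{n\,\varphi}$, where $\varphi$ solves a Hamilton--Jacobi equation. We then control what remains in the Fourier algebra of $W$.

The function $\varphi$ will be a power series in the entries of the permutation matrix.

\begin{definition}\label{series}
Let $\cY$ be the space of complex $n\times n$ matrices whose rows and columns all have sum 0. Let $\omega=(i,j;i',j')$ range over $\{1,\dots,n\}^4$. For $p\geq0$, let $\cH_p$ be the space of functions $f(\omega,Y)$ which are homogeneous polynomials of degree $p$ in $Y\in\cY$. Each such $f$ is a finite sum of terms
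\begin{align}
\big\langle g(i,j),\,Y^{\otimes p}\,h(i',j')\big\rangle,\qquad g(i,j),\ h(i',j')\in(\C^n)^{\otimes p}.\label{elem}
\end{align}
Let $\|g\|$ be the largest modulus of an entry of any $g(i,j)$, and let $|f|_\otimes$ be the infimum of $\sum\|g\|\,\|h\|$ over all these decompositions. For a series $f=\sum_pf_p$ with $f_p\in\cH_p$, let
\begin{align*}
\|f\|_{(R)}=\sum_{p\geq0}\,R^p\,|f_p|_\otimes.
\end{align*}

Let $e_{ii'}$ be the matrix units and let $\partial f$ be the derivative of $f(\omega,\cdot)$ in the direction
\begin{align*}
\Delta_\omega=e_{ij'}+e_{ji'}-e_{ii'}-e_{jj'}\in\cY.
\end{align*}
With $P_{ii'}=Y_{ii'}+n^{-2}$, let
\begin{align*}
(\Av f)(Y)=\frac12\,\sum_\omega\,P_{ii'}\,P_{jj'}\,f(\omega,Y).
\end{align*}
Finally, let $Y_w\in\cY$ be the matrix for which $P_{ii'}$ is $1/n$ if $i'=w(i)$ and 0 otherwise, and let
\begin{align*}
L_f\,u(w)=\frac1{2\,n}\,\sum_{i,j}\,f\big((i,j;w(i),w(j)),Y_w\big)\,\nabla_{ij}u(w).
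\end{align*}
\end{definition}

Observe that $L_1=L$. We have $|f_p(\omega,Y)|\leq|f_p|_\otimes\,(\sum|Y_{ii'}|)^p$, so $|\cdot|_\otimes$ is a norm and a series with $\|f\|_{(2)}<\infty$ converges at each $Y_w$. With $\omega=(i,j;w(i),w(j))$, we also have
\begin{align}
Y_{w\,\tau_{ij}}=Y_w+\Delta_\omega/n,\qquad
\frac1{2\,n}\,\sum_{i,j}\,f(\omega,Y_w)=n\,(\Av f)(Y_w).\label{jump}
\end{align}

\begin{lemma}\label{rules}
~
\begin{enumerate}
\item The norms $|\cdot|_\otimes$ and $\|\cdot\|_{(R)}$ are submultiplicative.
\item If $f\in\cH_p$ then $|\partial f|_\otimes\leq4\,p\,|f|_\otimes$.
\item $\Av$ maps $\cH_p$ into $\cH_p\oplus\cH_{p+1}\oplus\cH_{p+2}$, and its three components have norms at most $1/2$, $1$ and $1/2$. In particular, $\|\Av f\|_{(R)}\leq\frac12\,(1+R)^2\,\|f\|_{(R)}$.
\item If $f\in\cH_p$ does not depend on $\omega$ then $\Av\partial f=-p\,f$.
\end{enumerate}
\end{lemma}

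\begin{proof}
~
\begin{enumerate}
\item The product of two terms (\ref{elem}) is the term given by the tensor products of the $g$'s and of the $h$'s.
\item The derivative of (\ref{elem}) is a sum of $4\,p$ terms. In each of them, one tensor index of $g$ is set equal to $i$ or $j$, and the corresponding index of $h$ is set equal to $i'$ or $j'$.
\item Expand $P_{ii'}\,P_{jj'}$. A factor $Y_{ii'}$ turns $i$ and $i'$ into new tensor indices, while a factor $n^{-2}$ averages $g$ over $i$ and $h$ over $i'$. The same holds for $j$ and $j'$.
\item The rows and columns of $P$ have sum $1/n$. Hence $\frac12\sum_\omega P_{ii'}\,P_{jj'}\,\Delta_\omega=-Y$, and Euler's identity applies.\qedhere
\end{enumerate}
\end{proof}

We next need some standard facts about functions on $W$. The Fourier algebra norm $\|\chi\|_A$ is the infimum of $\sum\|\xi\|_{\ell^2}\,\|\eta\|_{\ell^2}$ over all expressions of $\chi(w)$ as a sum of coefficients $\langle\pi(w)\,\xi,\eta\rangle$ of unitary representations. It is submultiplicative and dominates the supremum norm. It is the sum of the norms of the isotypic components of $\chi$, and the norm of each component is attained with coefficients of the corresponding irreducible representation \cite{Eymard}.

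The irreducible representations of $W$ are indexed by the partitions $\mu$ of $n$. We call $n-\mu_1$ the \emph{level} of $\mu$. Let $\pi$ be the permutation representation on $\C^n$ and let $\Omega_q$ be the set of $q$-tuples of distinct indices, so that $\ell^2(\Omega_q)$ is a subrepresentation of $\pi^{\otimes q}$. By Young's rule \cite{Sagan}, $\ell^2(\Omega_q)$ contains every representation of level $q$, and $\pi^{\otimes q}$ contains only levels at most $q$.

The sum of all transpositions acts on the representation $\mu$ by the sum of the contents of $\mu$ (see \cite{DS}). That sum is at most $\sum_i\mu_i\,(\mu_i-1)/2\leq n\,(\mu_1-1)/2$. Therefore
\begin{align}
\hbox{$L$ acts on each isotypic component of level $q$ by a scalar $\leq-q/2$.}\label{gap}
\end{align}

\begin{definition}
Let $\chi_q$ be the sum of the components of level $q$ of $\chi$, so that $\chi_0$ is the mean of $\chi$. We write
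\begin{align*}
\|\chi\|_*=\sum_{q\geq0}\,2^q\,\|\chi_q\|_A,\qquad
\|\chi\|_*'=\sum_{q\geq1}\,q\,2^q\,\|\chi_q\|_A.
\end{align*}
\end{definition}

The second part of the next lemma is the central estimate. It says that $L_a$ costs one power of the level, which is what $L$ gains in (\ref{gap}), with a constant independent of $n$.

\begin{lemma}\label{Bernstein}
~
\begin{enumerate}
\item If the series $b$ does not depend on $\omega$ then $\|b(Y_w)\,\chi\|_*\leq\|b\|_{(2)}\,\|\chi\|_*$.
\item For every series $a$, we have $\|L_a\,\chi\|_*\leq4\,\|a\|_{(2)}\,\|\chi\|_*'$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the triangle inequality, we may assume that $a$ or $b$ is a single term (\ref{elem}) with $\|g\|=\|h\|=1$. In the case of $b$, we freeze $\omega$ at any value. We may likewise assume that $\chi$ has level $q$ and that
\begin{align*}
\chi(w)=\sum_{I\in\Omega_q}\,\xi(I)\,\eta(w\,I),\qquad\|\xi\|_{\ell^2}=\|\eta\|_{\ell^2}=\|\chi\|_A=1.
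\end{align*}

Let $\Pi$ be the orthogonal projection of $\C^n$ on the vectors of sum 0. At $Y=Y_w$, the term (\ref{elem}) equals
\begin{align*}
\big\langle\pi^{\otimes p}(w)\,\tilde g(i,j),\,\tilde h(i',j')\big\rangle,\qquad
\tilde g=n^{-p/2}\,\Pi^{\otimes p}g,\quad\tilde h=n^{-p/2}\,h.
\end{align*}
All the vectors $\tilde g(i,j)$ and $\tilde h(i',j')$ have $\ell^2$ norm at most 1. Thus $b(Y_w)\,\chi$ has levels at most $p+q$ and $A$-norm at most 1. This proves part 1.

For part 2, we have
\begin{align*}
2\,n\,L_a\chi(w)=\sum_{i,j}\sum_{I\in\Omega_q}\xi(I)\,\big[\eta(w\,\tau_{ij}I)-\eta(w\,I)\big]\,
\big\langle\pi^{\otimes p}(w)\,\tilde g(i,j),\tilde h(w(i),w(j))\big\rangle.
\end{align*}
A term vanishes unless $i\not=j$ and at least one of $i$, $j$ occurs in $I$. We group the remaining terms according to the positions of $i$ and $j$ in $I$.

Consider the terms with $i=I_l$ and $j\not\in I$, for a fixed $l$. Define two functions on $\Omega_{q+1}$ with values in $(\C^n)^{\otimes p}$ by
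\begin{align*}
\xi'(I,j)&=\xi(I)\,\tilde g(I_l,j),\\
\eta'(I',j')&=\big[\eta(I'_1,\dots,I'_{l-1},j',I'_{l+1},\dots,I'_q)-\eta(I')\big]\,\tilde h(I'_l,j').
\end{align*}
The terms in question add up to
\begin{align*}
\sum_{(I,j)\in\Omega_{q+1}}\big\langle\pi^{\otimes p}(w)\,\xi'(I,j),\,\eta'(w\,I,w(j))\big\rangle,
\end{align*}
which is a coefficient of $\ell^2(\Omega_{q+1})\otimes\pi^{\otimes p}$. Since $\|\xi'\|_{\ell^2}\leq\sqrt{n-q}$ and $\|\eta'\|_{\ell^2}\leq2\,\sqrt{n-q}$, its $A$-norm is at most $2\,(n-q)$. Counting also the case $j=I_l$, $i\not\in I$, there are $2\,q$ such groups.

Consider next the terms with $i=I_l$ and $j=I_{l'}$, for fixed $l\not=l'$. Let $\xi'(I)=\xi(I)\,\tilde g(I_l,I_{l'})$ and $\eta'(I')=[\eta(I'')-\eta(I')]\,\tilde h(I'_l,I'_{l'})$, where $I''$ is $I'$ with the entries $l$ and $l'$ exchanged. These terms add up to a coefficient of $\ell^2(\Omega_q)\otimes\pi^{\otimes p}$ of $A$-norm at most 2. There are $q\,(q-1)$ such groups.

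Altogether, $L_a\chi$ has levels at most $p+q+1$ and
\begin{align*}
\|L_a\chi\|_A\leq\frac{4\,q\,(n-q)+2\,q\,(q-1)}{2\,n}\leq2\,q.
\end{align*}
Hence $\|L_a\chi\|_*\leq4\cdot2^p\,q\,2^q$, as required.
\end{proof}

In the next two results, $r_t\in\cH_0$ and $v_t\in\cH_1$ are piecewise continuous functions of $t\in[0,T]$, $v_t$ does not depend on $\omega$, and
\begin{align}
|r_t|_\otimes\leq\eps,\qquad\int_0^te^{-(t-t')}\,|v_{t'}|_\otimes\,dt'\leq\eps\qquad(0\leq t\leq T).\label{small}
\end{align}

\begin{proposition}\label{phase}
There exist a series $\varphi_t$ which does not depend on $\omega$ and vanishes at $t=0$, and a scalar function $c(t)$, such that $\|\varphi_t\|_{(6)}\leq12\,\eps$ and
\begin{align}
\dot\varphi+c=\Av\big[(1+r)\,(e^{\partial\varphi}-1)\big]+v\label{HJ}
\end{align}
at the points of continuity of $r$ and $v$. The dot denotes the derivative in $t$.
\end{proposition}

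\begin{proof}
For series depending on $t$, let
\begin{align*}
N_0(f)=\sum_{p\geq0}6^p\,\sup_t|f_p(t)|_\otimes,\qquad
N_1(f)=\sum_{p\geq1}p\,6^p\,\sup_t|f_p(t)|_\otimes.
\end{align*}
By Lemma \ref{rules}, $N_0$ is submultiplicative, $N_0(\partial f)\leq\frac23\,N_1(f)$ and $N_0(\Av f)\leq\frac{49}2\,N_0(f)$.

We work in the Banach space, with norm $N_1$, of the series without constant term whose coefficients are continuous in $t$ and independent of $\omega$. Let $S(f)=(1+r)\,(e^f-1)-f$ and
\begin{align*}
(\Gamma\varphi)_p(t)=\int_0^te^{-p\,(t-t')}\,\big[\Av S(\partial\varphi)+v\big]_p(t')\,dt',\qquad p\geq1.
\end{align*}
By (\ref{small}), $N_1(\Gamma0)\leq6\,\eps$.

If $N_1(\varphi)\leq12\,\eps$ then $N_0(\partial\varphi)\leq8\,\eps$. On the ball $N_0(f)\leq8\,\eps$, the derivative of $S$ is the multiplication by $(1+r)\,e^f-1$, whose norm is at most $(1+\eps)\,e^{8\eps}-1<0.023$. The integration in $t'$ gains a factor $1/p$. On the ball $N_1(\varphi)\leq12\,\eps$, the Lipschitz constant of $\Gamma$ is therefore at most
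\begin{align*}
\frac{49}2\cdot0.023\cdot\frac23<\frac12.
\end{align*}
Thus $\Gamma$ maps this ball into itself and has a fixed point $\varphi$.

We have $\dot\varphi_p=-p\,\varphi_p+[\Av S(\partial\varphi)+v]_p$ for $p\geq1$, and the series of these derivatives converges for $N_0$. By part 4 of Lemma \ref{rules}, this is (\ref{HJ}), with $c$ the constant term of $\Av S(\partial\varphi)$.
\end{proof}

We can now combine the two estimates.

\begin{theorem}\label{core}
Assume (\ref{small}). Then the solution of
\begin{align}
\dot u=L_{1+r}\,u+n\,v(Y_w)\,u,\qquad u|_{t=0}=1,\label{evol}
\end{align}
does not vanish at any point of $[0,T]\times W$.
\end{theorem}

\begin{proof}
Take $\varphi$ and $c$ from Proposition \ref{phase} and let
\begin{align*}
\tilde\partial\varphi=n\,\big(\varphi(Y+\Delta_\omega/n)-\varphi(Y)\big)=\sum_{l\geq1}\,\frac{\partial^l\varphi}{l!\,n^{l-1}}.
\end{align*}
By Lemma \ref{rules}, $\|\partial^l\varphi_p/l!\|_{(2)}\leq\binom pl\,4^l\,2^{p-l}\,|\varphi_p|_\otimes$. Summing over $l$ and $p$, we see that each of
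\begin{align}
\|\partial\varphi\|_{(2)},\qquad\|\tilde\partial\varphi\|_{(2)},\qquad n\,\|\tilde\partial\varphi-\partial\varphi\|_{(2)}\label{three}
\end{align}
is at most $\|\varphi\|_{(6)}\leq0.03$.

Define $\chi$ by
\begin{align*}
u=\exp\Big(n\,\varphi_t(Y_w)+n\int_0^tc(t')\,dt'\Big)\,\chi.
\end{align*}
Then $\chi=1$ at $t=0$, and (\ref{jump}), (\ref{HJ}) and (\ref{evol}) give
\begin{align*}
\dot\chi=L\,\chi+L_a\,\chi+b(Y_w)\,\chi
\end{align*}
where
\begin{align*}
a=(1+r)\,e^{\tilde\partial\varphi}-1,\qquad
b=n\,\Av\big[(1+r)\,(e^{\tilde\partial\varphi}-e^{\partial\varphi})\big].
\end{align*}
From the bounds on (\ref{three}),
\begin{align*}
\|a\|_{(2)}&\leq(1+\eps)\,e^{0.03}-1\leq0.04,\\
\|b\|_{(2)}&\leq\tfrac92\,(1+\eps)\,e^{0.03}\cdot0.03\leq0.15.
\end{align*}

Consider the continuous function
\begin{align*}
\Theta(t)=|\chi_0|-\sum_{q\geq1}2^q\,\|\chi_q\|_A.
\end{align*}
We have $\Theta(0)=1$, $|\chi(w)|\geq\Theta$ for all $w$, and $\|\chi\|_*\leq\Theta+2\,\|\chi\|_*'$. Except at finitely many $t$,
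\begin{align*}
\chi(t+h)=(1+h\,L)\,\chi+h\,(L_a\,\chi+b\,\chi)+o(h).
\end{align*}
For small $h>0$, the operator $1+h\,L$ fixes $\chi_0$ and, by (\ref{gap}), multiplies $\|\chi_q\|_A$ by at most $1-h\,q/2$. By Lemma \ref{Bernstein}, the lower right derivative of $\Theta$ is therefore at least
\begin{align*}
\tfrac12\,\|\chi\|_*'-\|L_a\,\chi+b\,\chi\|_*
&\geq(0.5-0.16)\,\|\chi\|_*'-0.15\,(\Theta+2\,\|\chi\|_*')\\
&\geq-0.15\,\Theta.
\end{align*}
Hence $\Theta(t)\geq e^{-0.15\,t}>0$, and $u$ does not vanish.
\end{proof}

This gives the zero-free region in the trigonometric setting.

\begin{theorem}\label{trig}
Let $n\geq2$, $k>0$ and $\lambda,X\in\C^n$. If
\begin{align}
\|X\|\,\Big(2+\frac{\|\lambda\|}{1+k\,n}\Big)<\frac1{400}\label{domain}
\end{align}
then $G(\lambda,X)\not=0$ and $F(\lambda,X)\not=0$.
\end{theorem}

\begin{proof}
Fix $\delta>0$ and put $t=k\,n\,\log(s/\delta)$ in (\ref{ray}). The difference $\langle\lambda+\rho,X_w\rangle-n\,\langle\lambda+\rho,Y_w\,X\rangle$ does not depend on $w$. Up to a nonzero factor independent of $w$, the function $U_\delta$ is therefore the solution of (\ref{evol}) with
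\begin{align*}
v_t(Y)&=\frac s{k\,n}\,\langle\lambda+\rho,Y\,X\rangle,\\
r_t(\omega)&=\sgn(j-i)\,\zeta+(\zeta\,\coth\zeta-1),\qquad\zeta=s\,(x_{i'}-x_{j'})/2.
\end{align*}
Each of the two terms of $r_t$ is a function of $(i,j)$ times a function of $(i',j')$, so $|r_t|_\otimes\leq2\,\|X\|\leq\eps$. Since $s=\delta\,e^{t/(k\,n)}\leq1$ and $\|\rho\|\leq\theta/2$,
\begin{align*}
\int_0^te^{-(t-t')}\,|v_{t'}|_\otimes\,dt'
\leq\frac{\|\lambda+\rho\|\,\|X\|}{k\,n}\cdot\frac1{1+1/(k\,n)}
=\frac{\|\lambda+\rho\|\,\|X\|}\theta\leq\eps.
\end{align*}

After the time at which $s=1$, we continue for an additional time $T'\geq0$ with $r=v=0$. Condition (\ref{small}) still holds. By Theorem \ref{core}, the function $e^{T'L}\,U_\delta(1)$ has no zero on $W$.

Its value at the identity is holomorphic on the connected open set (\ref{domain}) and equals 1 when $X=0$. By Proposition \ref{iter}, it converges locally uniformly to $G(\lambda,X)$ if $T'=0$ and $\delta\to0$. It converges locally uniformly to $F(\lambda,X)$ if $T'\to\infty$ and $\delta\to0$, since $e^{T'L}$ tends to the average over $W$. Hurwitz's theorem concludes the proof.
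\end{proof}

Let $P_\mu$ denote the Jack polynomial with parameter $\alpha=1/k$.

\begin{corollary}
If $\mu$ is a partition with at most $n$ parts and $\|X\|\,(3+\mu_1/\theta)<\eps$ then $P_\mu(e^{x_1},\dots,e^{x_n})\not=0$.
\end{corollary}

\begin{proof}
We have $P_\mu(e^X)=P_\mu(1,\dots,1)\,F(\mu+\rho,X)$ and $\|\mu+\rho\|\leq\mu_1+\theta/2$.
\end{proof}

\begin{remark}
Solving for the logarithm of a perturbed state in a weighted $\ell^1$ norm goes back to Kirkwood and Thomas \cite{KT}. Norms of this kind are also used for matrix integrals in \cite{GN}. The norm $\|\cdot\|_*$ defines a Beurling--Fourier algebra in the sense of \cite{LST}. Its advantage here is that (\ref{gap}) and Lemma \ref{Bernstein} hold at all levels, including those comparable to $n$.
\end{remark}

\section{The Dunkl setting}\label{Dunkl}

As in \cite{Sawyer}, we reach the flat case by taking rational limits.

\begin{theorem}\label{flat}
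Let $n\geq2$, $k>0$ and $\lambda,X\in\C^n$. If
\begin{align*}
\|\lambda\|\,\|X\|<\frac{1+k\,n}{400}
\end{align*}
then $E(\lambda,X)\not=0$ and $J(\lambda,X)\not=0$.
\end{theorem}

\begin{proof}
The proof of Proposition \ref{iter}, with $T_\xi$ in place of $D_\xi$, shows that $E(\lambda,s\,X_w)$ solves (\ref{Volterra}) with $\delta=0$ and with $\cV(\sigma)$ replaced by the multiplication by $\langle\lambda,X_w\rangle$. In particular,
\begin{align}
|J(\lambda,X)|\leq e^{n\,\|\lambda\|\,\|X\|}.\label{upper}
\end{align}
If $(\lambda,X)$ is replaced by $(\lambda/\eta,\eta\,X)$ and $\eta\to0^+$, then $\cV(\sigma)$ tends to this multiplication operator, uniformly in $\sigma$. Hence $G(\lambda/\eta,\eta\,X)\to E(\lambda,X)$ and $F(\lambda/\eta,\eta\,X)\to J(\lambda,X)$ locally uniformly on $\C^n\times\C^n$.

Condition (\ref{domain}) becomes $\|X\|\,(2\,\eta+\|\lambda\|/\theta)<\eps$. For small $\eta$, it holds on any given compact subset of the domain in the statement. We conclude by Hurwitz's theorem.
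\end{proof}

The order $1+k\,n$ is the correct one.

\begin{proposition}
For every even $n$ and every $k>0$, the function $J$ has a zero with $\|\lambda\|\,\|X\|<2\,(1+k\,n)$.
\end{proposition}

\begin{proof}
Let $\lambda=(0,\dots,0,i\,z)$ and let $X$ have $n/2$ entries equal to 1 and $n/2$ entries equal to $-1$. In (\ref{rank}), we have $J(\lambda_0,\xi)=e^{-i\,z\sum_j\xi_j}$ and $\sum_px_p-\sum_j\xi_j=\sum_p\beta_p\,x_p$. Merging the weights within each block, as in \cite[Lemma 2.2]{Sawyer}, we find that $J(\lambda,X)$ is a constant multiple of
\begin{align*}
\int_{-1}^1e^{i\,z\,h}\,(1-h^2)^{k\,n/2-1}\,dh.
\end{align*}
This vanishes at the first positive zero $j_\nu$ of the Bessel function of order $\nu=\theta/2-1>-1$. Rayleigh's bound \cite[\S15.51]{Watson} gives $j_\nu^2<2\,(\nu+1)\,(\nu+3)=\theta\,(\theta+4)/2<4\,\theta^2$.
\end{proof}

The theorem also gives information on the kernel of the Abel transform in large rank.

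\begin{corollary}
Let $H$ have the density $\check K(\cdot,X)$ of (\ref{Laplace}) and let $\lambda$ be real. For every $d\geq1$, the $d$-th cumulant of $\langle\lambda,H\rangle$ has modulus at most
\begin{align*}
2\,n\,\|\lambda\|\,\|X\|\;d!\;\Big(\frac{400\,\|\lambda\|\,\|X\|}{1+k\,n}\Big)^{d-1}.
\end{align*}
\end{corollary}

\begin{proof}
Recall Carath\'eodory's inequality: if $\sum_{d\geq1}c_d\,z^d$ has real part at most $M$ on $|z|<R$, then $|c_d|\leq2\,M\,R^{-d}$. By Theorem \ref{flat} and (\ref{upper}), it applies to $\log J(z\,\lambda,X)$ with $R=\eps\,\theta/(\|\lambda\|\,\|X\|)$ and $M=n\,\eps\,\theta$.
\end{proof}

\begin{remark}
Since the constant in Theorem \ref{flat} is absolute, $k$ may depend on $n$. As $k\to0$, $n!\,J(\lambda,X)$ tends to the permanent of $(e^{\lambda_i\,x_j})$. In this limit we recover, with a worse constant, a special case of Barvinok's theorem on permanents \cite{Barvinok}.
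\end{remark}

\section{The topological expansion}\label{Top}

In this section, $k>0$ is fixed and we treat the two settings together.

\begin{definition}
For $\Lambda,X\in\C^n$, let
\begin{align*}
\cF_n&=\frac1{k\,n^2}\,\log J(k\,n\,\Lambda,X),&t&=\|X\|\,\|\Lambda\|&&\hbox{(Dunkl)},\\
\cF_n&=\frac1{k\,n^2}\,\log F(k\,n\,\Lambda,X),&t&=\|X\|\,(\|\Lambda\|+3)&&\hbox{(trigonometric)},
\end{align*}
where the logarithm vanishes at $X=0$. Let $\cF_{n,d}$ be the part of $\cF_n$ which is homogeneous of degree $d$ in $X$. The moments of $X$ are $M_r(X)=\frac1n\sum_ix_i^r$.
\end{definition}

By Theorems \ref{trig} and \ref{flat}, $\cF_n$ is holomorphic on the star-shaped domain $t<\eps$. By Proposition \ref{iter} and (\ref{upper}), $\Re\,\cF_n\leq t$ there. Carath\'eodory's inequality, applied on the line through $X$, gives
\begin{align}
|\cF_{n,d}|\leq2\,\eps\,(t/\eps)^d\qquad\hbox{for all $n$, $d$, $\Lambda$ and $X$.}\label{coef}
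\end{align}

We will show that this bound persists for complex values of $1/n$. We first describe the dependence on $n$. Let
\begin{align*}
c_{ij}=\frac{j-1}k-(i-1),\qquad q_d(\hbar)=\prod_{1\leq i,j\leq d}(1+c_{ij}\,\hbar)^d.
\end{align*}

\begin{lemma}\label{rational}
For $n\geq d$, we have $\cF_{n,d}=R_d(1/n)$, where $q_d(\hbar)\,R_d(\hbar)$ is a Laurent polynomial in $\hbar$ with exponents at most $4\,d^3$. Its coefficients are polynomials, independent of $n$, in the moments $M_r(X)$ and $M_r(\Lambda)$ with $r\leq d$.
\end{lemma}

\begin{proof}
We use the binomial formula of Okounkov and Olshanski \cite{OO} and its rational limit. As power series in $X$,
\begin{align*}
F(\lambda,X)&=\sum_\mu\,\frac{P^*_\mu(\lambda-\rho)\,Q_\mu(e^{x_1}-1,\dots,e^{x_n}-1)}{(k\,n)_\mu},\\
J(\lambda,X)&=\sum_\mu\,\frac{P_\mu(\lambda)\,Q_\mu(X)}{(k\,n)_\mu}.
\end{align*}
The sums are over the partitions with at most $n$ parts, and
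\begin{align*}
(k\,n)_\mu=(k\,n)^{|\mu|}\prod_{(i,j)\in\mu}(1+c_{ij}/n).
\end{align*}
The Jack polynomial $P_\mu$ and its multiple $Q_\mu$ are homogeneous of degree $|\mu|$, and they are polynomials in the power sums with coefficients independent of $n$. The shifted Jack polynomial $P^*_\mu(y)$ has top term $P_\mu(y)$. It is a polynomial, with coefficients independent of $n$, in the sums
\begin{align*}
\sum_{i=1}^n\,\big[(y_i-k\,i)^r-(-k\,i)^r\big],\qquad r\leq|\mu|.
\end{align*}
The first formula is stated in \cite{OO} when $\lambda-\rho$ is a partition. It extends to all $\lambda$ because, by (\ref{Volterra}), the Taylor coefficients of $F$ are polynomials in $\lambda$.

For $y=k\,n\,\Lambda-\rho$, we have $y_i-k\,i=k\,n\,\Lambda_i-k\,(n+1)/2$. In both formulae, each homogeneous part of degree at most $d$ of a numerator is therefore a polynomial in $n$ and in the first $d$ moments. Only $|\mu|\leq d$ contributes, so the restriction on the number of parts is void when $n\geq d$.

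The part of degree $d$ of the logarithm is a linear combination of products of at most $d$ such terms, with $\sum|\mu|\leq d$. Put $\hbar=1/n$ and multiply by $\hbar^2\,q_d(\hbar)/k$. All the factors $1+c_{ij}\,\hbar$ in the denominators cancel, and the exponents of $\hbar$ are at most $d^3+d+2\leq4\,d^3$.
\end{proof}

In order to vary $n$ while the moments stay fixed, we need a weak form of a theorem of Buchholtz \cite{Buchholtz}.

\begin{lemma}\label{moments}
For every $X\in\C^n$ and $d\geq1$, there exists $X'\in\C^d$ with $\|X'\|\leq5\,\|X\|$ and $M_r(X')=M_r(X)$ for $r\leq d$.
\end{lemma}

\begin{proof}
We may assume that $\|X\|=1$. Write the Taylor polynomial of order $d$ of
\begin{align*}
f(z)=\exp\Big(-d\sum_{r\leq d}M_r(X)\,z^r/r\Big)
\end{align*}
as $\prod_{i=1}^d(1-x_i'\,z)$. Comparing logarithms shows that $X'$ has the required moments.

The coefficients of $f$ are dominated by those of $(1-z)^{-d}$. For $|z|\leq1/5$, the Taylor remainder is thus at most $(2/5)^{d+1}\,2^d<(4/5)^d\leq|f(z)|$. The polynomial has no zero in this disc, so $\|X'\|<5$.
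\end{proof}

\begin{proposition}\label{complexn}
Let $\kappa=\max(1,1/k)$ and $C_k=2080\,\kappa$. For all $\Lambda$ and $X$, the function $R_d$ is holomorphic on the disc $|\hbar|\leq1/(C_k\,d^{13})$, and $|R_d(\hbar)|\leq(10^4\,t)^d$ there.
\end{proposition}

\begin{proof}
Take $X',\Lambda'\in\C^d$ from Lemma \ref{moments} and repeat each entry $l\geq2$ times. The resulting vectors of $\C^{l\,d}$ have the same first $d$ moments as $X$ and $\Lambda$, and their value of $t$ is at most 25 times the original one. By (\ref{coef}) and Lemma \ref{rational},
\begin{align*}
|R_d(1/(l\,d))|\leq S:=2\,\eps\,(10^4\,t)^d\qquad(l\geq2).
\end{align*}

Let $D=4\,d^3$, $l_0=\lceil64\,\kappa\,d^6\rceil\geq4\,D^2$ and $\hbar_0=1/(l_0\,d)$. Since $|c_{ij}|\leq\kappa\,d$, we have $1/2\leq|q_d(\hbar)|\leq2$ for $|\hbar|\leq\hbar_0$. The Laurent polynomial $f=q_d\,R_d$ is thus bounded by $2\,S$ at the points $1/(l\,d)$, $l\geq l_0$. These points tend to 0, so $f$ is a polynomial, of degree at most $D$.

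Let $M$ be the maximum of $|f|$ on $[0,\hbar_0]$. Markov's inequality gives $|f'|\leq2\,D^2\,M/\hbar_0$ on this interval. Every point of the interval is within $\hbar_0/l_0$ of one of the points above. Hence $M\leq2\,S+2\,D^2\,M/l_0$, and $M\leq4\,S$.

Repeated use of Markov's inequality now gives $|f^{(j)}(0)|\leq4\,S\,(2\,D^2/\hbar_0)^j$. For $|\hbar|\leq\hbar_0/(2\,D^2)$, it follows that $|f(\hbar)|\leq4\,e\,S$ and $|R_d(\hbar)|\leq8\,e\,S\leq(10^4\,t)^d$. Finally, $2\,D^2/\hbar_0=32\,l_0\,d^7\leq C_k\,d^{13}$.
\end{proof}

We write $R_d(\hbar)=\sum_{g\geq0}R_{g,d}\,\hbar^g$. By Lemma \ref{rational}, $R_{g,d}$ is a polynomial in the first $d$ moments of $X$ and $\Lambda$, whose coefficients depend only on $k$ and on the setting. The formal topological expansion is $\sum_gn^{-g}\,\cF^{(g)}$, where
\begin{align*}
\cF^{(g)}=\sum_{d\geq1}\,R_{g,d}.
\end{align*}

\begin{theorem}\label{expansion}
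Let $k>0$ and $t_0<10^{-4}$. In both settings, every series $\cF^{(g)}$ converges absolutely and uniformly for $t\leq t_0$. For every $h\geq1$, there is a constant $C=C(k,h,t_0)$ such that
\begin{align*}
\Big|\cF_n-\sum_{g=0}^{h-1}\,\frac{\cF^{(g)}}{n^g}\Big|\leq\frac C{n^h}
\end{align*}
for all $n\geq2$ and all $\Lambda,X\in\C^n$ with $t\leq t_0$.

In particular, $\cF_n$ converges as $n\to\infty$ along every sequence with $t\leq t_0$ for which the moments of $X$ and $\Lambda$ converge.
\end{theorem}

\begin{proof}
Proposition \ref{complexn} and Cauchy's estimate give $|R_{g,d}|\leq(C_k\,d^{13})^g\,(10^4\,t_0)^d$, which proves the first claim.

Let $y=C_k\,d^{13}/n$. We claim that
\begin{align*}
\Big|\cF_{n,d}-\sum_{g<h}R_{g,d}\,n^{-g}\Big|\leq(h+1)\,(2\,y)^h\,(10^4\,t_0)^d.
\end{align*}
If $y\leq1/2$ then $n\geq d$, so the left side is the tail of the Taylor series of $R_d$ at $1/n$. It is at most $2\,y^h\,(10^4\,t_0)^d$. If $y>1/2$, we bound the $h+1$ terms separately, using (\ref{coef}) for $\cF_{n,d}$. Each is at most $(2\,y)^h\,(10^4\,t_0)^d$.

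Summing over $d$ gives the estimate, with $C=(h+1)\,(2\,C_k)^h\sum_dd^{13\,h}\,(10^4\,t_0)^d$. The last statement follows from the case $h=1$ and dominated convergence.
\end{proof}

\begin{remark}
In the Dunkl setting, the coefficients of the $R_{g,d}$ are, up to normalization, the monotone double Hurwitz numbers of \cite{GGN} when $m=2$. For general $m$ they are the $b$-deformations of these numbers, with $b=1/k-1$ (see \cite{BCD}). The theorem shows that their generating series converge on a common domain and give the true asymptotics.

Apart from \cite{Novak} and the rank one results of \cite{GM}, the earlier analytic results known to us concern real arguments. The leading order was obtained in \cite{GZ,CGM} for $m=1,2$, and in \cite{GH} for Jack polynomials with general parameter. The expansion to all orders was obtained in \cite{GN} for $m=2$, and the first corrections for $m=1$ in \cite{FG}.

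The use of Markov's inequality for rational functions of $1/n$ in Proposition \ref{complexn} is borrowed from the polynomial method of \cite{CGTV}.
\end{remark}

\section{Conclusion}

The Laplace-type representation turns the multiplicity into the rate of a random walk on $W$. This is why a single argument covers all $m>0$ and both settings.

We have not determined the best constant in Theorem \ref{flat}, which lies between $1/400$ and 2. The domain in Theorem \ref{expansion} is smaller than the zero-free region because of the two applications of Lemma \ref{moments}. We have also not treated the root systems of type $B$, which contain the Br\'ezin--Gross--Witten integral and the rectangular spherical integrals. It is natural to try the method of Section \ref{Zeros} there, with signed permutations in place of permutations.

\end{document}
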